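\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\one}{\mathbf 1}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Derivation of the Gross-Pitaevskii Equation for Hard Spheres,\\ Uniformly in the Volume}
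\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ bosons in three dimensions with a repulsive pair interaction of scattering length $a$, which may have a hard core. In units of the healing length, we prove that the fraction of particles outside the solution of the time-dependent Gross-Pitaevskii (GP) equation is at most $Ce^{Ct}(\delta+a)$. Here $\delta$ measures the initial depletion and excess energy, and $C$ depends neither on $N$ nor on the volume. There are initial states with $\delta\le Ca$. The error is then $O(1/N)$ in the GP scaling, and it is of the order of the square root of the gas parameter in the thermodynamic limit. On the unit torus we also prove, for the same interactions, that the marginals of arbitrary states with bounded energy per particle converge to the unique solution of the GP hierarchy.
\end{abstract}

\section{Introduction}

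In a dilute Bose gas the interaction should affect the motion of the condensate only through the scattering length $a$. If $N$ particles occupy the normalized orbital $u_t$, the expected law is the Gross-Pitaevskii (GP) equation
\be\label{GP}
i\partial_tu=-\Delta u+2\lambda|u|^2u,\qquad \lambda=4\pi aN,
\ee
which conserves the energy $E(u)=\int(|\nabla u|^2+\lambda|u|^4)$.

Erd\H os, Schlein and Yau \cite{ESY06} considered the unit torus in the GP scaling $a=a_0/N$. They showed that the limit points of the marginal densities solve the hierarchy associated with \eqref{GP}. Their potential is smooth and small, their Hamiltonian is modified where three particles come close together, and their initial data satisfy $\la H^2\ra\le CN^2$. In \cite{ESY10,ESY09} they derived \eqref{GP} on $\R^3$ for the unmodified Hamiltonian, eventually for bounded, decaying potentials of any size and condensed data of energy $O(N)$. Pickl \cite{P} and Benedikter, de Oliveira and Schlein \cite{BOS} obtained rates of convergence. The optimal depletion $O(1/N)$ was proved by Brennecke and Schlein \cite{BS} for compactly supported potentials in $L^3$, and by Brennecke and Kroschinsky \cite{BK} for compactly supported potentials in $L^1$. A norm approximation was given in \cite{COS}.

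All these works share two restrictions. First, the potential is integrable. This excludes hard spheres, although they are covered by the static theory \cite{LSY,LS} and have recently been treated to Lee-Huang-Yang precision \cite{BBCOS}. Second, $Na$ is bounded, so that the gas fills a bounded number of healing volumes. The dynamical results on large systems that we know of, such as \cite{PPS,F}, concern mean-field interactions at high density, where the scattering length does not appear.

We remove both restrictions. Theorem \ref{main} gives the rate of \cite{BS,BK} for interactions that may have a hard core, with constants independent of the volume. Theorem \ref{hier} treats general initial data in the setting of \cite{ESY06}. It needs no modification of the Hamiltonian, no smallness or local regularity of the potential, and no bound on $\la H^2\ra$.

\section{Definition of the Model and the Main Results}

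\subsection{The Hamiltonian}

Let $\Lambda$ be either $\R^3$ or the torus $(\R/L\mathbb Z)^3$ with $L\ge1$, and let $|x|$ be the distance to the origin. Let $V:[0,\infty)\to[0,\infty]$ be measurable, and suppose that for some $R\ge1$
\be\label{V}
V(r)\le Rr^{-4}\qquad\text{for }r\ge R .
\ee
We normalize its scattering length to one. This means that the infimum of $\int_{\R^3}(|\nabla f|^2+\frac12Vf^2)$ over $1-f\in\dot H^1(\R^3)$ is $4\pi$. Put $v(x)=a^{-2}V(|x|/a)$ and
\be
H_N=-\sum_{j=1}^N\Delta_j+\sum_{i<j}v(x_i-x_j).
\ee
This operator is defined by its quadratic form on the symmetric functions in $H^1(\Lambda^N)$ with finite potential energy. It acts on the $L^2$ closure of this form domain. Hard spheres correspond to $V=\infty$ on $[0,1]$ and $V=0$ elsewhere.

We write $\Psi_t=e^{-itH_N}\Psi_0$. Its $k$-particle marginals, of trace one, are $\gamma^{(k)}_{N,t}$, and $\gamma_t=\gamma^{(1)}_{N,t}$. Scalar products are antilinear in the first argument.

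\subsection{The Main Results}

For a normalized solution of \eqref{GP} let $\mu_t=i\partial_tu_t$, $p_t=|u_t\ra\la u_t|$ and $q_t=1-p_t$. The initial error is
\be\label{delta}
\delta=1-\la u_0,\gamma_0u_0\ra+\Big[N^{-1}\la\Psi_0,H_N\Psi_0\ra-E(u_0)-2\Re\la q_0\mu_0,\gamma_0u_0\ra\Big]_+ .
\ee

\begin{theorem}\label{main}
Let $u\in C([0,T];H^4(\Lambda))$ solve \eqref{GP} with $\|u_t\|_2=1$. Suppose that for some $M\ge1$ and all $t\in[0,T]$,
\be\label{hyp}
\lambda\ge1/M,\qquad\|u_t\|_{H^4}\le M,\qquad\lambda^{1/2}\|u_t\|_{W^{4,\infty}}\le M .
\ee
There is a constant $C$, depending only on $R$ and $M$, with the following properties.
\begin{itemize}
\item[i)] For every normalized $\Psi_0$ in the form domain of $H_N$ and all $t\in[0,T]$,
\be\label{bound}
1-\la u_t,\gamma_tu_t\ra\le Ce^{Ct}(\delta+a).
\ee
\item[ii)] If $a\le1/C$, there is such a $\Psi_0$ with $\delta\le Ca$.
\end{itemize}
\end{theorem}

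\begin{remark}[GP scaling]\rm
Let $a=a_0/N$, with $\Lambda$ the unit torus or $\R^3$. Then \eqref{hyp} holds on every bounded time interval if $u_0\in H^6$. This is somewhat more regularity than the $H^4$ required in \cite{BS,BK}. Clearly
$\delta\le C\tr|\gamma_0-p_0|+|N^{-1}\la\Psi_0,H_N\Psi_0\ra-E(u_0)|$.
For $\delta=O(1/N)$, the number of excitations stays bounded as $N\to\infty$. This order cannot be improved, already for regular potentials; see \cite{COS} and \cite[Remark 2]{BK}.
\end{remark}

\begin{remark}[Thermodynamic limit]\rm
Consider a gas of density $\rho$ and scattering length $\mathfrak a$, and measure lengths in units of $(\rho\mathfrak a)^{-1/2}$. Then $a=(\rho\mathfrak a^3)^{1/2}$ and $Na=L^3$. The function $\varphi=L^{3/2}u$ solves $i\partial_t\varphi=-\Delta\varphi+8\pi|\varphi|^2\varphi$, and \eqref{hyp} amounts to a bound on $\|\varphi_t\|_{W^{4,\infty}}$. For example, $\varphi$ may be any smooth periodic solution with $|\varphi|^2$ of mean one, and $L$ any multiple of its period. In \eqref{bound} one may let $L\to\infty$ at fixed $\rho\mathfrak a^3$. For the data of part ii), the depletion is at most $Ce^{Ct}(\rho\mathfrak a^3)^{1/2}$, the order predicted by Bogoliubov theory.
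\end{remark}

The second theorem gives no rate, but it assumes neither condensation nor a relation between the many-body energy and $E$. Let $\cS_t$ be the flow of \eqref{GP} on $H^1$ of the unit torus, which is globally defined \cite{B}.

\begin{theorem}\label{hier}
Let $L=1$ and $a=a_0/N$. Let $\Psi_{N,0}$ be normalized, with $\la\Psi_{N,0},H_N\Psi_{N,0}\ra\le CN$. Suppose that for a probability measure $\nu$ on the unit sphere of $L^2(\Lambda)$ and all $k$ we have $\gamma^{(k)}_{N,0}\to\int|\varphi\ra\la\varphi|^{\otimes k}d\nu(\varphi)$ in trace norm. Then for all $k$ and $t\ge0$, in trace norm,
\be\label{limit}
\gamma^{(k)}_{N,t}\longrightarrow\gamma^{(k)}_t=\int|\cS_t\varphi\ra\la\cS_t\varphi|^{\otimes k}\,d\nu(\varphi).
\ee
\end{theorem}

By the energy bound and the quantum de Finetti theorem \cite{HM}, every subsequence has a further subsequence along which such a $\nu$ exists, and $\nu$ is carried by $H^1$. Hence all limit points of the marginals solve the GP hierarchy
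\be\label{GPH}
i\partial_t\gamma^{(k)}=\sum_{i=1}^k[-\Delta_i,\gamma^{(k)}]+8\pi a_0\sum_{i=1}^k\tr_{k+1}\big[\delta(x_i-x_{k+1}),\gamma^{(k+1)}\big].
\ee

\section{Idea of the Proof}

We single out one particle $x$ and compare $\Psi_t(x,X)$ with $u_t(x)J(x,X)\chi_t(X)$. Here $\chi_t$ solves the $(N-1)$-particle Schr\"odinger equation. The function $J$ is the Jastrow factor between $x$ and the other particles, divided by its typical value. The difference
\[
\xi=\Psi-uJ\chi
\]
satisfies the hard core condition, and $\|\xi\|^2$ is comparable to the depletion up to $O(a)$. Completing a square in the single variable $x$ shows that the excess energy controls $\nabla_x\xi$. Testing the Schr\"odinger equation against $gJ\chi$ shows that the overlap of $g\chi$ with $\xi$ obeys the linearized GP equation, up to quadratic errors. The choices $g=u$ and $g=i\partial_tu$ then close a Gronwall estimate.

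Only first derivatives of $\Psi$ occur. Clusters of particles need no cutoff in the Hamiltonian, because $J$ is exponentially small near them. All errors are fluctuations of sums over particles with summable weights, and we estimate them per unit volume.

Several ingredients come from earlier work. Factoring out the correlations is the strategy of \cite{ESY06}. The relation $\xi=0$ for Jastrow states, in grand canonical form, is the basis of the energy computation in \cite{BBCOS}. A Gronwall estimate for a renormalized number of excitations plus an energy with the linear term in \eqref{delta} is the scheme of \cite{BS,BK}; see also \cite{P}. The test functions $gJ\chi$ resemble those of Cioranescu and Murat for perforated domains \cite{CM}. Our fluctuation bounds are modeled on Stein's method and on the isometry for Skorokhod integrals.

\section{Construction of the Approximate Solution}\label{sec:con}

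\subsection{Reduction to bounded potentials}

Replace $V$ by $\min(V,k)$ and let $k\to\infty$. The quadratic forms increase to that of $H_N$, and the scattering lengths increase to $1$. By the monotone convergence theorem for forms \cite{Si}, the evolutions of a vector in the form domain of $H_N$ converge in norm, locally uniformly in time. Truncation does not increase the energy.

We may therefore assume that $V$ is \emph{bounded}, with scattering length in $[1-a,1]$, provided that no estimate depends on $\sup V$. We keep $\lambda=4\pi aN$. Only part ii) of Theorem \ref{main} needs a further limiting argument. We may also assume that $a$ is small, since otherwise \eqref{bound} is trivial.

Outside Section \ref{sec:hier}, the constants in $\ls$ and $O(\cdot)$ depend only on $R$, $M$ and a length $\ell$, which will be fixed in terms of $M$. Note that $1/N\ls a$ and $|u|^2\ls1/\lambda$.

\subsection{The Jastrow factor}

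The following lemma is proved in Appendix \ref{app}. Put $\varpi(x)=a(1+|x|)^{-4}$.

\begin{lemma}\label{two}
For $0<\ell\le1/8$ and small $a$ there is an even Lipschitz function $f=1-\om$ on $\Lambda$, with $0<f\le1$ and $\Delta f$ bounded, with the following properties. Set
\[
\sigma=\tfrac12vf,\qquad W=\sigma-\Delta f,\qquad\fe=|\nabla f|^2+\sigma f .
\]
Then $\|\om\|_1\le C_0a\ell^2$ with an absolute constant $C_0$, and
\be\label{om}
\varpi+|W|\ls\om,\qquad\om*\om\ls a\varpi,\qquad\|\om\|_2+\|\nabla\om\|_1+\|\nabla\om\|_2^2+\|\sigma\|_1\ls a .
\ee
Moreover, for $\kappa=\sigma$ and for $\kappa=\fe$,
\be\label{del}
\|N\kappa*F-\lambda F\|_\infty\ls a\lambda\|F\|_{W^{2,\infty}} .
\ee
\end{lemma}

Let $m=N\om*|u|^2$. We take $\ell$ so small that $m\le1$. Then $|\nabla m|\ls1$ and $\|\nabla m\|_2^2\ls\lambda$. For $X=(x_1,\dots,x_n)$ with $n\le N$, we write $\kappa_j=\kappa(x-x_j)$. A superscript $(j)$ means that $x_j$ is deleted from $X$. Derivatives without an index act on $x$. Define
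\be
\begin{gathered}
J=e^{m(x)}\prod_jf_j,\qquad U=\sum_j\om_j,\qquad\Phi=U-m,\\
S=e^{-U}\Big(|\nabla U|^2+\sum_j\big(|\nabla\om_j|^2+\sigma_j\big)\Big).
\end{gathered}
\ee
We have $J,J^{(j)}\ls e^{-U}$ and $S^{(j)}\ls S$. Also $\nabla J=-J\nabla\Phi-\sum_j\om_jJ^{(j)}\nabla\om_j$. The Schwarz inequality therefore gives
\be\label{gradJ}
|\nabla J|^2+\sum_j\big(|\nabla_jJ|^2+v_jJ^2\big)\ls(|\nabla m|^2+S)e^{-U/2}.
\ee
From $\frac14\Delta(J^2)=|\nabla J|^2+\frac12J^2\Delta\log J$ we obtain the identity
\be\label{idJ}
|\nabla J|^2+\tfrac12\sum_jv_jJ^2=\tfrac14\Delta(J^2)-\tfrac12J^2\Delta m+\tfrac12\sum_j(\fe+fW)_j(J^{(j)})^2 .
\ee
For functions of $(x,X)$ we use the form and the norm
\[
h(\zeta,\zeta')=\iint\Big(\nabla\bar\zeta\cdot\nabla\zeta'+\tfrac12\sum_jv_j\bar\zeta\zeta'\Big),\qquad\|\zeta\|_h^2=h(\zeta)+\|\zeta\|^2,
\]
where $h(\zeta)=h(\zeta,\zeta)$. If $\zeta$ is symmetric in all $n+1$ variables, then $h(\zeta)=\la\zeta,H_{n+1}\zeta\ra/(n+1)$.

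A function $g$ on $\Lambda$ is called \emph{regular} if $\|g\|_{H^2}\ls1$ and $\|g\|_{W^{2,\infty}}\ls\lambda^{-1/2}$. By \eqref{hyp}, both $u$ and $\mu$ are regular, and $|\partial_t\mu|\ls\lambda^{-1/2}$.

\section{Hardy Type Inequalities and Fluctuation Estimates}

The first lemma holds for every configuration, however crowded.

\begin{lemma}\label{hardy}
Uniformly in $X$ and $z$, with all integrals over $x$,
\begin{gather}
\int S|\zeta|^2\ls\|\zeta\|_{H^1}^2,\qquad\int\om(x-z)S\ls a,\qquad\int S\ls\lambda,\label{H1}\\
\int S\,\one_{U>3}\ls\int\Big(U+\sum_j(|\nabla\om_j|^2+\sigma_j)\Big)\one_{U>3}.\label{H2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\tilde U=\sum_j(\om_j-\om_j^2/4)$, so that $3U/4\le\tilde U\le U$. Since $-\Delta\om=\sigma-W$,
\[
-\Delta U\ge-CU,\qquad-\Delta\tilde U\ge\tfrac12\sum_j(\sigma_j+|\nabla\om_j|^2)-CU .
\]
Hence $B=2-e^{-U}-e^{-\tilde U}$ satisfies
\[
0\le B\le2,\qquad|\nabla B|^2\ls S,\qquad S\le-2\Delta B+C\min(U,1).
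\]
Multiply the last inequality by $|\zeta|^2$ and use $\int(-\Delta B)|\zeta|^2\le2\|\zeta\nabla B\|\|\nabla\zeta\|$. This gives the first bound in \eqref{H1}. The other two follow on multiplying by $\om(x-z)$ and by $1$, because $\|\Delta\om\|_1\ls a$ and $\int U\ls\lambda$.

For \eqref{H2}, put $F(s)=(e^{-3}-e^{-s})_+$. Then $\int|\nabla U|^2e^{-U}\one_{U>3}=\int F(U)(-\Delta U)$, and $-\Delta U\le\sum_j\sigma_j+CU$.
\end{proof}

From now on $\chi$ is a symmetric function of $n\in\{N-1,N-2\}$ variables with $\|\chi\|\le3$. We write
\[
\alpha(\chi)=\|q_1\chi\|^2,\qquad\eps_\chi=a+\alpha(\chi),\qquad\chi'(Y)=\int\bar u(y)\chi(y,Y)\,dy .
\]
Thus $\chi=u\otimes\chi'+q_1\chi$. We also have $\alpha(\chi')\le\alpha(\chi)$ and $|\chi'(Y)|^2\le\int|\chi(y,Y)|^2dy$. The expectation per unit volume of $F(x,X)$ is
\[
[F]=[F]_\chi=\frac1\lambda\iint F(x,X)|\chi(X)|^2\,dx\,dX .
\]
Note that $[\sum_j\om_j^2]\ls a$.

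\begin{lemma}\label{dens}
Let $D=J-1+\Phi$. With an absolute constant $C_1$,
\be\label{D1}
[(J-1)^2]+[|D|]\le Ca+C_1\ell^2\alpha(\chi).
\ee
The same holds with $\chi'$ in place of $\chi$. Moreover,
\be\label{D2}
\Big[\sum_j\sigma_j(J^{(j)}-1)^2\Big]+[(1+S)\one_{U>3}]\ls\eps_\chi .
\ee
\end{lemma}

\begin{proof}
Let $\mathsf T(s)=\max(-1,\min(s,1))$ and $A=[\Phi\mathsf T(\Phi)]=[\min(|\Phi|,\Phi^2)]$, which is finite. The kernel $k(x,y)=\om(x-y)-m(x)/N$ satisfies
\[
\int k|u(y)|^2dy=0,\qquad\int|k||u(y)|^2dy\le2/N,\qquad\int|k|\,dx\le2C_0a\ell^2 .
\]
We have $\Phi=\sum_jk(x,x_j)+O(m/N)$ and $|\mathsf T(\Phi)-\mathsf T(\Phi^{(1)})|\le\om_1$. By symmetry,
\[
A=n\,[k(x,x_1)\mathsf T(\Phi^{(1)})]+O(a).
\]
Insert $\chi=u\otimes\chi'+q_1\chi$. The term with two factors $u\otimes\chi'$ vanishes on integrating over $x_1$. The term with two factors $q_1\chi$ is at most $c\ell^2\alpha(\chi)$, where $c$ denotes absolute constants. By the Schwarz inequality, the mixed terms are at most $c(\ell^2\alpha(\chi)[\mathsf T(\Phi^{(1)})^2])^{1/2}$. Since $[\mathsf T(\Phi^{(1)})^2]\le2A+Ca$, we conclude that
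\[
A\le Ca+c\ell^2\alpha(\chi).
\]
Now $\Phi\ge-1$ and $|\prod_jf_j-e^{-U}|\le\sum_j\om_j^2$. Hence
$(J-1)^2+|D|\le c\min(|\Phi|,\Phi^2)+c\sum_j\om_j^2$,
which proves \eqref{D1}. The argument applies to $\chi'$ without change.

If $\kappa\ge0$, $\|\kappa\|_1\ls a$ and $0\le F\ls1$, the same decomposition of $\chi$ gives
\[
\Big[\sum_j\kappa_jF^{(j)}\Big]_\chi\ls[F]_{\chi'}+\alpha(\chi).
\]
Take $\kappa=\sigma+|\nabla\om|^2$, and $F=(J-1)^2$ or $F=\one_{\Phi>1}$. On $\{U>3\}$ we have $\Phi^{(j)}>1$ for all $j$, and $1+U\ls\min(|\Phi|,\Phi^2)$. So \eqref{D2} follows from \eqref{H2}.
\end{proof}

The next two lemmas are proved in Section \ref{sec:err}. The first says that the other particles act on $gJ$ like the potential $\lambda|u|^2$.

\begin{lemma}\label{corr}
Let $h_0=-\Delta+\lambda|u|^2$. For regular $g$ and all $\zeta(x,X)$,
\[
\big|h(gJ\chi,\zeta)-\la(h_0g)\chi,\zeta\ra\big|\ls\eps_\chi^{1/2}\|\zeta\|_h .
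\]
\end{lemma}

\begin{lemma}\label{curr}
Let $\chi\in H^1$, $\xi'(y,Y)=\chi(y,Y)-u(y)J(y,Y)\chi'(Y)$ and $d=\|\nabla_y\xi'\|^2$. Put $P=\sum_j\om_j\nabla_j\chi$ and $\fp=N\om*(\bar u\nabla u)$. Then
\[
\|\nabla_1\chi\|^2\ls1+d,\qquad\lambda^{-1}\|e^{-U/4}(P-\fp\chi)\|^2\ls\eps_\chi+d .
\]
\end{lemma}

\section{Energy Estimate}\label{sec:en}

Let $\chi$ be as above, and let $\Psi(x,X)$ be symmetric in all $n+1$ variables, with $\|\Psi\|\le3$. To this pair we associate
\begin{gather*}
\beta=\Psi-u\otimes\chi,\qquad\xi=\Psi-uJ\chi,\qquad\eps=a+\|\beta\|^2,\\
\psi(x)=\int\bar\chi\,\beta\,dX,\qquad\tau(x)=\int(J^2-1)|\chi|^2dX .
\end{gather*}
For a symmetric function $\Xi$, let $\gamma_\Xi$ be its one-particle marginal, of trace $\|\Xi\|^2$, and let $w_\Xi=q\gamma_\Xi u$. We put $\varrho(x)=\gamma_\chi(x;x)$ and $\tilde\varrho=\varrho-\|\chi\|^2|u|^2$.

Clearly $\alpha(\Psi)\le\|\beta\|^2$. By the symmetry of $\Psi$, $\|q_1\chi\|\le\|q_1\Psi\|+\|\beta\|\le2\|\beta\|$, and so $\eps_\chi\ls\eps$. By \eqref{D1},
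\[
\|\beta-\xi\|^2\le M^2[(J-1)^2]\le Ca+4C_1M^2\ell^2\|\beta\|^2 .
\]
We now fix $\ell$ so that, in addition, $4C_1M^2\ell^2\le1/4$. Then
\be\label{equiv}
\eps\ls a+\|\xi\|^2\ls\eps .
\ee

\begin{lemma}\label{lin}
For real $F$ with $|F|\ls1$, and for complex $G\in L^2$ with $|G|\ls\lambda^{-1/2}$,
\begin{gather}
\|w_\Psi-q\psi\|+\|w_\Psi-w_\chi\|\ls\eps,\label{L1}\\
\int F\tilde\varrho=2\Re\la Fu,q\psi\ra+O(\eps),\label{L2}\\
\la G\chi,\xi\ra=\la G,\psi\ra-\tfrac12\int\bar Gu\,\tau+O(\eps).\label{L3}
\end{gather}
\end{lemma}

\begin{proof}
We have $w_\Psi=\int(q\beta)\overline{\Psi'}\,dX$ and $\|\Psi'-\chi\|\le\|\beta\|$. This bounds the first term in \eqref{L1}.

For a unit vector $g\perp u$, let $\mathcal O=n^{-1}\sum_{j\le n}(|u\ra\la g|)_j$, acting on $X$. Then $\|\mathcal O\chi\|^2\le\alpha(\chi)$. Since $\|[\mathcal O,\mathcal O^*]\|\le1/n$, also $\|\mathcal O^*\chi\|^2\ls\eps$. Expanding $\Psi=u\otimes\chi+\beta$ gives
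\[
\la g,w_\Psi-w_\chi\ra=\la\Psi,\mathcal O\Psi\ra-\la\chi,\mathcal O\chi\ra=O(\eps),
\]
which completes \eqref{L1}.

Splitting $\gamma_\chi$ into blocks with respect to $p$ and $q$ gives $\int F\tilde\varrho=2\Re\la Fu,w_\chi\ra+O(\alpha(\chi))$, and hence \eqref{L2}. Finally, \eqref{L3} follows from $J-1=\frac12(J^2-1)-\frac12(J-1)^2$ and \eqref{D1}.
\end{proof}

\begin{lemma}\label{self}
Let $g$ be regular and $G=\bar gu$. Up to errors $O(\eps)$, each of
\[
\iint G\Big(\sum_j|\nabla_jJ|^2+\tfrac12\sum_jv_jJ^2\Big)|\chi|^2,\qquad\iint G\Big(|\nabla J|^2+\tfrac12\sum_jv_jJ^2\Big)|\chi|^2
\]
equals $\lambda\int G(\varrho+|u|^2\tau)$. Consequently,
\be\label{hh}
h(gJ\chi,uJ\chi)=\|\chi\|^2\la g,h_0u\ra+\lambda\int\bar gu\,\tilde\varrho+\tfrac12\int\big(\overline{h_0g}\,u+\bar g\,h_0u\big)\tau+O(\eps).
\ee
\end{lemma}

\begin{proof}
We have $\|G\|_{W^{2,\infty}}\ls1/\lambda$ and $\|G\|_1\ls1$. We claim that for real even $\kappa$ with $\|\kappa\|_1\ls a$,
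\be\label{A}
\iint G\sum_j\kappa_j(J^{(j)})^2|\chi|^2=N\int(\kappa*G)\varrho+N\int G(\kappa*|u|^2)\tau+O(\eps).
\ee
Write $(J^{(j)})^2=1+((J^{(j)})^2-1)$. The $1$ gives the first term, and replacing $n$ by $N$ costs $O(1/N)$. In the rest, take $j=1$ and insert $\chi=u\otimes\chi'+q_1\chi$. The terms containing $q_1\chi$ are $\ls([(J-1)^2]_{\chi'}\alpha(\chi))^{1/2}+\alpha(\chi)\ls\eps$. What remains is $\int Z|\chi'|^2$, where
\[
Z(Y)=n\int G(\kappa*|u|^2)(J(x,Y)^2-1)\,dx .
\]
Here $|Z|\ls1$ and $|Z(X)-Z(X^{(1)})|\ls\|\om\|_1/\lambda\ls1/N$. Therefore $\int Z|\chi'|^2=\int Z|\chi|^2+O(\eps)$, and \eqref{A} follows.

The first integral in the lemma is \eqref{A} with $\kappa=\fe$, and \eqref{del} evaluates it.

For the second we use \eqref{idJ}, and \eqref{A} with $\kappa=\fe+fW$. On the right side of \eqref{A} we may replace $fW$ by $W$, since $\|\om W\|_1\ls a^2$. Up to $O(\eps)$ we get
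\[
\tfrac14\int\tau\Delta G-\tfrac12\int G\Delta m\,(\tau+\|\chi\|^2)+\tfrac N2\int((\fe+W)*G)\varrho+\tfrac N2\int G((\fe+W)*|u|^2)\tau .
\]
By \eqref{D1}, $\tau=-2(N\om*\varrho-\|\chi\|^2m)$ up to an error of $L^1$ norm $O(\lambda\eps)$. Use this in the first term, together with $\Delta\om=W-\sigma$ and $\Delta m=N(W-\sigma)*|u|^2$. All terms containing $W$ or $\|\chi\|^2$ cancel, leaving
\[
\tfrac N2\int((\fe+\sigma)*G)\varrho+\tfrac N2\int G((\fe+\sigma)*|u|^2)\tau .
\]
Now apply \eqref{del}. To obtain \eqref{hh}, add the terms in which $g$ or $u$ is differentiated. After an integration by parts they equal $\|\chi\|^2\la\nabla g,\nabla u\ra-\frac12\int(u\Delta\bar g+\bar g\Delta u)\tau$.
\end{proof}

\begin{proposition}\label{energy}
If $h(\Psi)<\infty$, the excess energy $\cE(\Psi)=h(\Psi)-E(u)\|\Psi\|^2-2\Re\la\mu,w_\Psi\ra$ satisfies
\[
\tfrac12h(\xi)-C\eps\le\cE(\Psi)\le\tfrac32h(\xi)+C\eps .
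\]
\end{proposition}

\begin{proof}
Expand $h(\Psi)=h(\xi)+2\Re h(uJ\chi,\xi)+h(uJ\chi)$. Use Lemma \ref{corr} and \eqref{L3} for the middle term, and \eqref{hh} for the last. The terms with $\tau$ cancel. Since $\la u,h_0u\ra=E(u)$,
\[
h(\Psi)=h(\xi)+E(u)\|\chi\|^2+2\Re\la h_0u,\psi\ra+\lambda\int|u|^2\tilde\varrho+O(\eps+\eps^{1/2}\|\xi\|_h).
\]
Split $\psi=p\psi+q\psi$, and note that $\|\Psi\|^2=\|\chi\|^2+2\Re\la u,\psi\ra+\|\beta\|^2$. By \eqref{L1}, \eqref{L2} and $\mu=h_0u+\lambda|u|^2u$, we find $\cE(\Psi)=h(\xi)+O(\eps+\eps^{1/2}\|\xi\|_h)$. The claim follows from \eqref{equiv}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{The linearized Gross-Pitaevskii equation}

We may assume that $\delta\le1/2$. Let
\[
\chi_0=\Psi_0'/\|\Psi_0'\|,\qquad\chi_t=e^{-itH_{N-1}}\chi_0 .
\]
We use the notation of Section \ref{sec:en} for the pair $(\Psi_t,\chi_t)$ and the orbital $u_t$. Both functions are normalized, so
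\be\label{phase}
2\Re\la u,\psi\ra=-\|\beta\|^2 .
\ee
For $g=u$ and $g=\mu$ define
\[
b(g)=\la gJ\chi,\Psi\ra-\tfrac12\la gJ\chi,uJ\chi\ra-\tfrac12\la g,u\ra=\la gJ\chi,\beta\ra-\tfrac12\iint\bar gu(J-1)^2|\chi|^2 .
\]
The first expression, and then the second together with \eqref{D1}, give
\be\label{b}
\|\xi\|^2=-2\Re b(u),\qquad b(g)=\la g,\psi\ra+O(\eps).
\ee
With $\xi'$ as in Lemma \ref{curr}, put $\cD=\eps+h(\xi)+h(\xi')$.

\begin{proposition}\label{evol}
Let $h_1=-\Delta+2\lambda|u|^2$. For $g=u$ and $g=\mu$,
\[
i\frac d{dt}b(g)=\la(h_1-i\partial_t)g,\psi\ra+2\lambda\int\bar gu\,\tilde\varrho+O(\cD).
\]
\end{proposition}

\begin{proof}
Since $V$ is bounded, $\Psi$ and $\chi$ belong to $C(H^1)\cap C^1(H^{-1})$, and $J$ is Lipschitz. This justifies the following computations. The two Schr\"odinger equations give $i\frac d{dt}\la gJ\chi,\Psi\ra=\cR(\Psi)$, where
\be\label{R}
\begin{split}
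\cR(\zeta)={}&h(gJ\chi,\zeta)-\la i\partial_t(gJ)\chi,\zeta\ra\\
&+\sum_j\iint\bar g\Big(\tfrac12v_jJ\bar\chi\zeta+\nabla_jJ\cdot(\bar\chi\nabla_j\zeta-\zeta\nabla_j\bar\chi)\Big).
\end{split}
\ee
We treat $\cR(\xi)$ and $\cR(uJ\chi)$ separately.

\smallskip
\emph{Step 1: the term $\cR(\xi)$.} Integrate by parts in $x_j$, and use $(-\Delta_j+\frac12v_j)J=W_jJ^{(j)}$. This gives
\be\label{R2}
\begin{gathered}
\cR(\xi)=h(gJ\chi,\xi)-\la(i\partial_tg)J\chi,\xi\ra+\la g\mathcal Y,\xi\ra,\\
\mathcal Y=\sum_jW_jJ^{(j)}\chi-2\sum_jJ^{(j)}\nabla\om_j\cdot\nabla_j\chi-i(\partial_tm)J\chi .
\end{gathered}
\ee
In both sums write $J^{(j)}=J+\om_jJ^{(j)}$. The second parts are bounded pointwise by
\[
C\Big(\sum_j\om_j^2\Big)^{1/2}|\chi|\qquad\text{and}\qquad CS^{1/2}\Big(\sum_j\om_j^2|\nabla_j\chi|^2\Big)^{1/2}.
\]
By \eqref{H1} and Lemma \ref{curr}, they contribute $O((a+ad)^{1/2}\|\xi\|_h)=O(\cD)$.

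Next, $[J^2(\sum_jW_j-NW*|u|^2)^2]\ls\eps$. On $\{U\le4\}$ this is Lemma \ref{weight} below, with $G=1$. On $\{U>4\}$ the integrand is bounded, and \eqref{D2} applies.

Finally, $\sum_j\nabla\om_j\cdot\nabla_j\chi=\operatorname{div}P$. By \eqref{gradJ} and \eqref{H1},
$\|e^{U/4}\nabla(\bar gJ\xi)\|\ls\lambda^{-1/2}\|\xi\|_h$.
Integrating by parts in $x$ and using Lemma \ref{curr}, we can replace $P$ by $\fp\chi$ at a cost $O(\cD)$. The continuity equation for $u$ gives $2\operatorname{div}\fp=\Delta m-i\partial_tm$. Thus $\mathcal Y$ has been replaced by
\[
(NW*|u|^2-\Delta m)J\chi=(N\sigma*|u|^2)J\chi .
\]
By \eqref{del} and \eqref{D1} we may further replace it by $\lambda|u|^2\chi$. We may likewise drop $J$ from the second term of $\cR(\xi)$. Put $G=(h_1-i\partial_t)g$. Lemma \ref{corr} and \eqref{L3} now yield
\be\label{step1}
\cR(\xi)=\la G\chi,\xi\ra+O(\cD)=\la G,\psi\ra-\tfrac12\int\bar Gu\,\tau+O(\cD).
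\ee

\emph{Step 2: the remaining terms.} For Lipschitz $F(X)$,
\[
i\frac d{dt}\int F|\chi|^2=\int\Big(i\partial_tF|\chi|^2+\sum_j\nabla_jF\cdot(\bar\chi\nabla_j\chi-\chi\nabla_j\bar\chi)\Big).
\]
Take $F=\frac12\int\bar guJ^2dx$ and subtract the result from $\cR(uJ\chi)$. The terms containing $\nabla_j\chi$ or $\partial_tJ$ cancel exactly. Including also the derivative of $\frac12\la g,u\ra$, we obtain
\[
\begin{split}
i\frac d{dt}b(g)-\cR(\xi)={}&h(gJ\chi,uJ\chi)+\iint\bar gu\sum_j\Big(|\nabla_jJ|^2+\tfrac12v_jJ^2\Big)|\chi|^2\\
&-\la g,\mu\ra-\tfrac12\int\big(\overline{i\partial_tg}\,u+\bar g\mu\big)\tau .
\end{split}
\]
By Lemma \ref{self} and $\mu=h_1u$, the right side equals $2\lambda\int\bar gu\tilde\varrho+\frac12\int\bar Gu\,\tau+O(\eps)$. Adding \eqref{step1} completes the proof.
\end{proof}

\subsection{Proof of part i)}

For $g=u$ we have $(h_1-i\partial_t)g=0$, and $\int|u|^2\tilde\varrho$ is real. Hence $\frac d{dt}\Re b(u)=O(\cD)$.

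For $g=\mu$, differentiating \eqref{GP} gives $(h_1-i\partial_t)\mu=-2i\lambda(\partial_t|u|^2)u$. Also $\Im(\bar\mu u)=-\frac12\partial_t|u|^2$. Therefore
\[
\frac d{dt}\Re b(\mu)=\lambda\int\partial_t|u|^2\,\big(2\Re(\bar u\psi)-\tilde\varrho\big)+O(\cD)=O(\cD),
\]
by \eqref{L2} and \eqref{phase}. Since $h(\Psi_t)$ and $E(u_t)$ are constant, the functional
\[
\mathcal F(t)=h(\Psi_t)-E(u_t)-2\Re b(\mu)+C_2\big(\|\xi\|^2+a+\delta\big)
\]
satisfies $|\mathcal F'|\ls\cD$ for any fixed $C_2$.

It remains to bound $\cD$ by $\mathcal F$. The number $\la u,\mu\ra$ is real. By \eqref{b}, \eqref{phase} and \eqref{L1}, the first three terms of $\mathcal F$ thus add up to $\cE(\Psi_t)+O(\eps)$. The operator $H_{N-1}$, acting on $X$, is nonnegative, is bounded above by $H_N$, and commutes with $p$ acting on $x$. Hence
\[
\la\chi_0,H_{N-1}\chi_0\ra\le\frac{\la\Psi_0,H_N\Psi_0\ra}{1-\alpha(\Psi_0)} .
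\]
As $h(\Psi_0)\ls1$, conservation of energy gives $h(\chi_t)\le h(\Psi_t)+C(\delta+a)$. With \eqref{L1} this implies
$\cE(\chi_t)\le\cE(\Psi_t)+C(\eps+\delta)$.
Apply Proposition \ref{energy} to both pairs $(\Psi_t,\chi_t)$ and $(\chi_t,\chi_t')$. We get
\[
h(\xi)+h(\xi')\le4\cE(\Psi_t)+C(\eps+\delta).
\]
By \eqref{equiv}, $\cD\ls\mathcal F$ if $C_2$ is large enough.

Initially $\|\beta\|^2\le2\alpha(\Psi_0)$ and $\cE(\Psi_0)\le\delta$, so $\mathcal F(0)\ls\delta+a$. Gronwall's lemma gives
\[
1-\la u_t,\gamma_tu_t\ra=\alpha(\Psi_t)\le\cD\ls e^{Ct}(\delta+a).\tag*{\qed}
\]

\subsection{Proof of part ii)}

At $t=0$ consider the Jastrow functions
\[
\Theta_n=\prod_{j\le n}u(x_j)e^{m(x_j)}\prod_{i<j\le n}f(x_i-x_j).
\]
Let $\chi=\Theta_{N-1}/\|\Theta_{N-1}\|$ and $\Psi=uJ\chi$. Then $\Psi$ is a multiple of $\Theta_N$, so it is symmetric. Also $\|\Psi\|\le3$ and $\xi=0$. By \eqref{equiv}, $\eps\ls a$. Hence $\|\Psi\|\ge1/2$ and $\alpha(\Psi)\ls a$, and Proposition \ref{energy} gives $\cE(\Psi)\ls a$. So $\Theta_N/\|\Theta_N\|$ has $\delta\ls a$.

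For unbounded $V$, apply this to $\min(V,k)$. The corresponding functions $f$ decrease in $k$, so $\Theta_N$ converges in $L^2$ by dominated convergence. The limit is nonzero. Indeed, $f\ge1/2$ for $|x|\ge2a$, and the union of $N$ balls of radius $2a$ has $|u|^2$-measure $O(a^2)<1$. Lower semicontinuity of each truncated form, followed by monotone convergence, shows that the normalized limit lies in the form domain and has $\delta\ls a$. \qed

\section{Convergence to the Gross-Pitaevskii Hierarchy}\label{sec:hier}

We now prove Theorem \ref{hier} on an arbitrary interval $[0,T]$. As in Section \ref{sec:con}, we may take $V$ bounded, with a bound depending on $N$. Constants may now depend on $a_0$, $R$, $T$, $k$, the test functions and the energy bounds.

\subsection{A commutator estimate}

Here we use a Jastrow factor of shorter range. Let $r=N^{-1/2}$, and let $\vartheta$ be a smooth radial cutoff that equals $1$ for $|x|\le1/2$ and $0$ for $|x|\ge1$. With $\om_0$ from Appendix \ref{app}, redefine
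\[
f=1-\om=1-\vartheta(x/r)\om_0,\qquad J=\prod_jf_j,\qquad W=(-\Delta+\tfrac12v^<)f,
\]
where $v^<=v\one_{|x|\le r}$. Then $W$ is radial and supported in $|x|\le r$, and
\begin{gather*}
|W|\ls ar^{-3},\qquad\textstyle\int W=4\pi a(1+o(1)),\qquad\|v-v^<\|_1\ls a^2/r,\\
\|\nabla f\|_{6/5}\ls ar^{1/2},\qquad\textstyle\int(|\nabla f|^2+v^<f^2)\ls a,\qquad\sup_X\|1-J\|_2^2\ls r^2 .
\end{gather*}
By \eqref{idJ} with $m=0$, the product $\tilde J$ of any $\tilde n$ of the factors $f_j$ satisfies
\be\label{sub}
\int\Big(|\nabla\tilde J|^2+\tfrac12\sum v_j^<\tilde J^2\Big)dx\ls a\tilde n,
\ee
where the sum runs over these factors.

For symmetric functions of $N-O(1)$ variables, put $\|\Xi\|_*^2=\|\Xi\|^2+N^{-1}\la\Xi,H\Xi\ra$. For smooth $g$ define
\[
A_g\Theta(X)=\int\bar g(x)J(x,X)\Theta(x,X)\,dx .
\]
In operator norm, $A_g$ differs by $o(1)$ from the same operator with $J=1$. The adjoint $A_g^*\Xi$ is the symmetrization of $gJ\Xi$. By the product rule and the bounds above, $A_g$ and $A_g^*$ are uniformly bounded in $\|\cdot\|_*$.

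Let $\delta_s=s^{-3}\delta_1(\cdot/s)$, where $\delta_1$ is a smooth radial probability density supported in the unit ball and $s<1/4$.

\begin{lemma}\label{comm}
For fixed $s$, in the sense of forms,
\[
\la\Xi,(A_gH-HA_g)\Theta\ra=\Big\la\Big(-\Delta g+8\pi a\sum_j\delta_s(x-x_j)g\Big)\Xi,\Theta\Big\ra+O\big(s^{1/2}+o(1)\big)\|\Xi\|_*\|\Theta\|_* .
\]
\end{lemma}

\begin{proof}
Let $\|\Xi\|_*=\|\Theta\|_*=1$. The left side is \eqref{R} without the time derivative, with $\chi=\Xi$ and $\zeta=\Theta$. By the Schwarz inequality, $v-v^<$ contributes $O((Na^2/r)^{1/2})=o(1)$. As in \eqref{R2}, the rest is
\[
h(gJ\Xi,\Theta)+\Big\la g\sum_jW_jJ^{(j)}\Xi,\Theta\Big\ra-2\Big\la g\sum_jJ^{(j)}\nabla\om_j\cdot\nabla_j\Xi,\Theta\Big\ra,
\]
with $v^<$ in $h$. By the H\"older and Sobolev inequalities in $x$, the last term is $O(N\|\nabla f\|_{6/5})=o(1)$.

Call $j$ \emph{bad} if another point of $X$ lies within distance $2r$ of $x_j$, and \emph{good} otherwise. The Sobolev inequality in $x_1$ gives
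\[
\|\one_{1\text{ bad}}\,\Xi\|^2\ls(Nr^3)^{2/3}=o(1).
\]
Let $\tilde J$ be the product of the bad factors. Then $J=\tilde J-\sum_{j\text{ good}}\om_j$, and each good ball $\{|x-x_j|<r\}$ is disjoint from all the other balls. Move the derivatives of $g$ as at the start of the proof of Lemma \ref{corr} in Section \ref{sec:err}, and apply \eqref{sub} to $\tilde J$. This gives
\[
h(gJ\Xi,\Theta)=\Big\la\Big(-\Delta g+\sum_{j\text{ good}}W_jg\Big)\Xi,\Theta\Big\ra+o(1).
\]
For good $j$ we also have $W_jJ^{(j)}=W_j$. For the bad ones,
\[
\Big\|\sum_{j\text{ bad}}|W_j|\Big\|_{H^{-1}}^2\ls a^2\sum_{j\text{ bad}}\sum_i\frac1{|x_i-x_j|+r}.
\]
The expectation of this with respect to $|\Xi|^2$ is $\ls Na^2/r+\|\one_{1\text{ bad}}\Xi\|\,\||x_1-x_2|^{-1}\Xi\|=o(1)$, by Hardy's inequality. Since $\Theta$ is bounded in $H^1_x$, the commutator equals $\la(-\Delta g+2\sum_jW_jg)\Xi,\Theta\ra+o(1)$.

Finally, $\tilde W=W-(\int W)\delta_s$ is radial and has integral zero. By Newton's theorem its Coulomb potential is supported in $|x|\le s$, and
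\[
\Big\|\sum_j\tilde W_j\Big\|_{H^{-1}}^2\ls a^2\sum_{i,j}\frac{\one_{|x_i-x_j|\le2s}}{|x_i-x_j|+r}.
\]
By Hardy's inequality the expectation is $O(s)+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{hier}}

In the first three steps we assume that $\Psi_{N,0}$ has spectral support in $\{H_N\le KN\}$.

\smallskip
\emph{Step 1: the hierarchy.} Let $B=A_{g_1}\cdots A_{g_k}$ and $\tilde B=A_{\tilde g_1}\cdots A_{\tilde g_k}$, and put $\mathbf g=\otimes_ig_i$, $\tilde{\mathbf g}=\otimes_i\tilde g_i$. Then
\begin{gather*}
\la\tilde B\Psi_t,B\Psi_t\ra=\la\mathbf g,\gamma^{(k)}_{N,t}\tilde{\mathbf g}\ra+o(1),\\
i\frac d{dt}\la\tilde B\Psi_t,B\Psi_t\ra=\la\tilde B\Psi_t,(BH-HB)\Psi_t\ra-\la(\tilde BH-H\tilde B)\Psi_t,B\Psi_t\ra .
\end{gather*}
Expand the commutators factor by factor and apply Lemma \ref{comm}. For fixed $s$ the resulting operators are bounded, so we can afterwards replace $J$ by $1$ in all factors. We obtain the right side of \eqref{GPH}, tested against $\mathbf g,\tilde{\mathbf g}$ and with $\delta_s$ in place of $\delta$, up to an error $O(s^{1/2})+o(1)$.

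The derivative is in particular bounded. The kinetic energy bound makes the marginals precompact in trace norm. Along a subsequence they therefore converge for all $k$ and $t$. By the quantum de Finetti theorem the limits are $\int|\varphi\ra\la\varphi|^{\otimes k}d\nu_t$, with $\nu_t$ a probability measure on the unit sphere and $\int\|\varphi\|_{H^1}^2d\nu_t\ls1$.

Now let $s\to0$. For $\varphi\in H^1$ we have $\delta_s*|\varphi|^2\to|\varphi|^2$ in $L^2$, with norm at most $\|\varphi\|_4^2\ls\|\varphi\|_{H^1}^{3/2}$. By dominated convergence, the limits solve \eqref{GPH} weakly.

\smallskip
\emph{Step 2: $\nu_t$ has bounded support in $H^1$.} Let $B=A_g^k$ with $\|g\|_2=1$. Put $\Pi=\one(H_{N-k}>2KN)$, $\Pi_0=\one(H_N\le KN)$ and $Q=\Pi B\Pi_0$. Then
\[
Q=H^{-1}QH-H^{-1}\Pi(BH-HB)\Pi_0 .
\]
By Lemma \ref{comm}, the form $BH-HB$ is uniformly bounded with respect to $\|\cdot\|_*$. Hence $\|H^{1/2}Q\|\le\frac12\|H^{1/2}Q\|+O(N^{-1/2})$, and so
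\[
\la B\Psi_t,HB\Psi_t\ra\le2KN\|B\Psi_t\|^2+o(1).
\]
Bound $H$ from below by $(N-k)$ times a bounded truncation of $-\Delta_1$. Let $N\to\infty$, and then remove the truncation. This gives
\[
\int\|\nabla\varphi\|^2|\la g,\varphi\ra|^{2k}d\nu_t\le2K\int|\la g,\varphi\ra|^{2k}d\nu_t\qquad\text{for all }k .
\]
Let $\varphi_0\in\operatorname{supp}\nu_t$, and take $\|g-\varphi_0\|<\eta$. As $k\to\infty$, the normalized measures $|\la g,\varphi\ra|^{2k}d\nu_t$ concentrate on $\{|\la g,\varphi\ra|\ge1-3\eta\}$. This set therefore contains a unit vector $\varphi$ with $\|\nabla\varphi\|^2\le2K+1$. Letting $\eta\to0$ gives $\|\nabla\varphi_0\|^2\le2K+1$.

\smallskip
\emph{Step 3: uniqueness.} We use the following theorem of Sohinger \cite[Theorem 4.6]{So}. Consider mild solutions of \eqref{GPH} on the three-dimensional torus that are, at each time, weak-$*$ limits of marginals of symmetric $N$-particle density matrices, and for which the trace of $\prod_{i\le k}(1-\Delta_i)\gamma_t^{(k)}$ is at most $C^k$, uniformly on $[0,T]$. Such solutions are determined by their initial data. (The theorem is stated there with the coupling constant and the side length normalized. Their values play no role in its proof.)

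By Step 2 our limit satisfies this bound, and its collision terms are bounded in Hilbert-Schmidt norm. Testing against plane waves shows that it is a mild solution. The family $\int|\cS_t\varphi\ra\la\cS_t\varphi|^{\otimes k}d\nu_0$ is another solution in this class, so the two coincide.

\smallskip
\emph{Step 4: removal of the spectral cutoff.} For general data, project $\Psi_{N,0}$ onto $\{H_N\le KN\}$ and normalize. This does not increase the energy. It changes all marginals, at all times, by $O(K^{-1/2})$ in trace norm. Any subsequence has a further subsequence along which, for each large integer $K$, the projected data satisfy \eqref{limit} with some measure $\nu^K$.

We may take $\nu$ and $\nu^K$ invariant under phase rotations, so that they are determined by their moments. The integrals $\int\|\varphi\|_{H^1}^2d\nu^K$ are bounded uniformly in $K$. Thus the $\nu^K$ are tight on balls of $H^1$, which are compact in $L^2$, and $\nu^K\to\nu$ weakly. On each such ball $\cS_t$ is continuous in $L^2$, by conservation of energy and local well-posedness in $H^s$ for $1/2<s<1$ \cite{B}. Letting $K\to\infty$ proves \eqref{limit}. \qed

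\section{Control of the Error Terms}\label{sec:err}

We return to the notation of Sections \ref{sec:con}--\ref{sec:main}, and prove Lemmas \ref{corr} and \ref{curr}. For $F(y;Y)$ symmetric in $Y$, put $\cC F(X)=\sum_jF(x_j;X^{(j)})$. Then $\|\cC F\|\le n\|F\|$, and
\be\label{iso}
\|\cC F\|^2=n\|F\|^2+n(n-1)\int\overline{F(y;z,Y)}\,F(z;y,Y)\,dy\,dz\,dY .
\ee
We write $Y+z$ for the configuration $Y$ with the point $z$ added, and $\chi''=(\chi')'$.

\begin{lemma}\label{weight}
Let $\kappa$ be real, with $|\kappa|\ls\om$. Let $G(x,Y)$ be real, scalar or vector valued, symmetric in $Y$, and such that
\be\label{G}
|G|^2\ls1+S,\qquad|G(x,Y+z)-G(x,Y)|\ls\om(x-z)(1+S(x,Y))^{1/2}+|\nabla\om(x-z)| .
\ee
Then $Z_\kappa[G]=\sum_j\kappa_jG^{(j)}-N(\kappa*|u|^2)G$ satisfies $[\one_{U\le4}|Z_\kappa[G]|^2]\ls\eps_\chi$.
\end{lemma}

\begin{proof}
Put $\bar\kappa=\kappa*|u|^2$, $k(x,y)=\kappa(x-y)-\bar\kappa(x)$ and $\varsigma=\om^2*|u|^2$. Then
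\[
\int k|u|^2dy=0,\qquad\int|k||u|^2dy\ls1/N,\qquad\bar\kappa^2+\int k^2|u|^2dy\ls\varsigma .
\]
By \eqref{H1} and $\varsigma\ls a^2/\lambda$, uniformly in $y$ and in the configuration,
\be\label{kk}
\int|k(x,y)|(1+S)\,dx\ls a,\qquad\int\varsigma\,(1+S)\,dx\ls a^2 .
\ee
We have
\[
Z_\kappa[G]=\sum_jk(x,x_j)G^{(j)}+\bar\kappa\Big(\sum_jG^{(j)}-NG\Big).
\]
On $\{U\le4\}$ the square of the second term is $\ls N\varsigma(1+S)$, by \eqref{G}. It therefore contributes $O(a)$.

In the $j$-th summand of the first term write $\chi=q_j\chi+p_j\chi$. On $\{U\le4\}$ we have $\sum_j|k(x,x_j)|\ls1$. By the Schwarz inequality and \eqref{kk}, the $q$ part contributes at most
\[
\frac C\lambda\sum_j\iint|k(x,x_j)||G^{(j)}|^2|q_j\chi|^2\ls\alpha(\chi).
\]
The $p$ part is $\cC F$ with $F=k(x,y)u(y)G(x,Y)\chi'(Y)$, and here we drop the indicator. After integration over $x$ and division by $\lambda$, the first term of \eqref{iso} is $O(a)$, by \eqref{kk}. The second is at most $\lambda^{-1}n^2\|I\|^2$, where
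\[
I(x,Y)=\int k(x,z)\bar u(z)G(x,Y+z)\chi'(z,Y)\,dz .
\]
Insert $\chi'=u\otimes\chi''+q_1\chi'$, and call the two parts $I_1$ and $I_2$. In $I_1$ we may subtract $G(x,Y)$ from $G(x,Y+z)$, because $\int k|u|^2dz=0$. The Schwarz inequality and \eqref{G} then give
\[
|I_1|^2\ls\varsigma\,\frac a\lambda(1+S)|\chi''|^2,\qquad|I_2|^2\ls\frac1N\int|k(x,z)|\big(1+S(x,Y+z)\big)|q_1\chi'|^2dz .
\]
By \eqref{kk}, $\|I\|^2\ls a^3/\lambda+a\alpha(\chi)/N$. Hence $\lambda^{-1}n^2\|I\|^2\ls a+\alpha(\chi)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{corr}]
We first show that
\be\label{gradD}
[\one_{U\le4}|\nabla D|^2]\ls\eps_\chi .
\ee
For $0\le s\le1$ let
\[
J_s=e^{sm}\prod_j(1-s\om_j),\qquad G_s=J_s\nabla m-\sum_jJ_s^{(j)}\nabla\om_j .
\]
Then $G_0=-\nabla\Phi$ and $G_1=\nabla J$, and differentiation gives $\partial_sG_s=mG_s-\sum_j\om_jG_s^{(j)}$. Thus
\[
\nabla D=-\int_0^1Z_\om[G_s]\,ds .
\]
On $\{U\le4\}$ we may multiply $G_s$ by a Lipschitz cutoff in $U$ that equals $1$ for $U\le4$ and $0$ for $U\ge5$. The product satisfies \eqref{G} uniformly in $s$, because
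\begin{gather*}
G_s=-J_s\nabla\Phi-s\sum_j\om_jJ_s^{(j)}\nabla\om_j,\\
G_s(x,Y+z)=(1-s\om(x-z))G_s(x,Y)-J_s(x,Y)\nabla\om(x-z).
\end{gather*}
So \eqref{gradD} follows from Lemma \ref{weight}.

An integration by parts gives
\[
h(gJ\chi,\zeta)-\la(h_0g)\chi,\zeta\ra=\mathcal L(\bar g\zeta)+\iint\bar\chi\,(J-1)(2\nabla\bar g\cdot\nabla\zeta+\zeta\Delta\bar g),
\]
where
\[
\mathcal L(\phi)=\iint\bar\chi\Big(\nabla J\cdot\nabla\phi+\sum_j\sigma_jJ^{(j)}\phi-\lambda|u|^2\phi\Big).
\]
The term with $J-1$ is controlled by \eqref{D1}. Let $\theta$ be a Lipschitz function of $U$ that equals $1$ for $U\le3$ and $0$ for $U\ge4$. Then $|\nabla\theta|^2\ls S$. By \eqref{H1}, both $\phi_1=\theta\bar g\zeta$ and $\phi_2=(1-\theta)\bar g\zeta$ satisfy $\|\phi_i\|_h\ls\lambda^{-1/2}\|\zeta\|_h$.

The function $\phi_2$ vanishes for $U\le3$. The Schwarz inequality, \eqref{gradJ} and \eqref{D2} give
\[
|\mathcal L(\phi_2)|\ls[(1+S)\one_{U>3}]^{1/2}\|\zeta\|_h\ls\eps_\chi^{1/2}\|\zeta\|_h .
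\]
For $\phi_1$ we use $\nabla J=\nabla D-\nabla\Phi$ and $\Delta\Phi=Z_W[1]-\sum_j\sigma_j+N\sigma*|u|^2$. This gives
\[
\mathcal L(\phi_1)=\iint\bar\chi\Big(\nabla D\cdot\nabla\phi_1+Z_W[1]\phi_1+\sum_j\sigma_j(J^{(j)}-1)\phi_1+(N\sigma*|u|^2-\lambda|u|^2)\phi_1\Big).
\]
As $\phi_1$ vanishes for $U\ge4$, the first two terms are controlled by \eqref{gradD} and Lemma \ref{weight}. For the third, use $\sigma\le\frac12v$, the Schwarz inequality and \eqref{D2}. The fourth is $O(a\|g\|_2\|\zeta\|)$ by \eqref{del}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{curr}]
Let $\Gamma(y,Y)=\nabla_y(u(y)J(y,Y))$. By \eqref{gradJ}, \eqref{H1} and $\varpi\ls\om$, uniformly in $Y$ and $z$,
\be\label{Gam}
\int|\Gamma|^2dy\ls1,\qquad\int\varpi(y-z)|\Gamma|^2dy\ls1/N .
\ee
We have $\nabla_y\chi=\nabla_y\xi'+\Gamma\chi'$, which gives the first claim. Write $\om_x(y)=\om(x-y)$, and let $p_y,q_y$ act on the variable $y$. Then
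\[
P=\cC(\om_x\nabla_y\xi')+\cC(p_y\om_x\Gamma\chi')+\cC(q_y\om_x\Gamma\chi').
\]

\emph{The first term.} Its square is at most $U\,\cC(\om_x|\nabla_y\xi'|^2)$. With the weight $e^{-U/2}$, it contributes $\ls\lambda^{-1}n\|\om\|_1d\ls d$.

\emph{The second term.} We have $p_y\om_x\Gamma=N^{-1}u(y)(\fp(x)+\tilde\fp(x,Y))$, where
\[
\tilde\fp(x,Y)=-N\int\nabla_y\big(\om(x-y)\bar u(y)\big)\,u(y)\,(J(y,Y)-1)\,dy .
\]
The kernel acting on $J-1$ is bounded by $Ca^{-1}(\om+|\nabla\om|)(x-y)$, which has $L^1$ norm $O(1)$. By Young's inequality, $\tilde\fp$ contributes $\ls[(J-1)^2]_{\chi'}\ls\eps_\chi$. The part with $\fp$ equals $\fp N^{-1}\sum_jp_j\chi$. It differs from $\fp\chi$ by a vector of squared norm $\ls\|\fp\|_2^2(\alpha(\chi)+N^{-2})\ls\lambda\eps_\chi$.

\emph{The third term.} We use \eqref{iso}. Its first term contributes $\ls\lambda^{-1}n\|\om\|_2^2\ls a$. For the second, put
\[
\Omega(y,z,Y)=q_z\big(\Gamma(y,Y+z)\chi'(z,Y)\big).
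\]
Moving each projection to the other side of the scalar product, we see that the integral in \eqref{iso} equals
\[
\int\om_x(y)\om_x(z)\,\overline{\Omega(y,z,Y)}\cdot\Omega(z,y,Y).
\]
Apply the Schwarz inequality, integrate over $x$, and use $\om*\om\ls a\varpi$. The contribution is then $\ls N\int\varpi(y-z)|\Omega|^2$.

Since $q_z$ annihilates $u(z)\Gamma(y,Y)\chi''(Y)$, we have $\Omega=q_z(\Omega_1+\Omega_2)$, where
\[
\Omega_1=\Gamma(y,Y+z)(q_1\chi')(z,Y),\qquad\Omega_2=-u(z)\nabla_y\big(\om(y-z)u(y)J(y,Y)\big)\chi''(Y).
\]
From $q_z=1-p_z$ and $\varpi*|u|^2\ls1/N$ we get
\[
N\int\varpi(y-z)|\Omega|^2\ls\int\big(N\varpi(y-z)+1\big)\big(|\Omega_1|^2+|\Omega_2|^2\big).
\]
The term with $\Omega_1$ is $O(\alpha(\chi))$ by \eqref{Gam}. For $\Omega_2$ we use $(N\varpi+1)|u(z)|^2\ls1$. By \eqref{Gam}, this term is $\ls\|\nabla\om\|_2^2+\|\om\|_2^2\ls a$.
\end{proof}

\appendix
\section{Properties of the Two Body Problem}\label{app}

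We prove Lemma \ref{two}. Let $f_0=1-\om_0$ solve $(-\Delta+\frac12v)f_0=0$ on $\R^3$, with $f_0\to1$ at infinity. Put $\sigma_0=\frac12vf_0\ge0$. Then $0<f_0\le1$, and $\om_0=\sigma_0*(4\pi|x|)^{-1}$. The function $f_0$ decreases when $v$ increases. Moreover,
\[
\int\sigma_0=\int\big(|\nabla f_0|^2+\sigma_0f_0\big)\in[4\pi a(1-a),4\pi a].
\]
Newton's theorem gives $\om_0\le a/|x|$ and $|\nabla\om_0|\le a/|x|^2$. By \eqref{V}, $v\le Ra^2|x|^{-4}$ for $|x|\ge Ra$. So the mass of $\sigma_0$ in $\{|x|\le2Ra\}$ is at least $\pi a$, and $\om_0\ge a/(4|x|+8Ra)$.

Let $\Upsilon(x)=\ell^3(\ell^2+|x|^2)^{-2}$ on $\R^3$, and let $\Upsilon$ be the periodization of this function if $\Lambda$ is a torus. In both cases $\Upsilon$ is comparable to $\ell^3(\ell+|x|)^{-4}$ with absolute constants, and $|\nabla\Upsilon|+|\Delta\Upsilon|\ls\Upsilon$. With the cutoff $\vartheta$ of Section \ref{sec:hier}, define
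\[
\om=\vartheta(x/2\ell)\,\om_0+(1-\vartheta(x/2\ell))\,a\Upsilon .
\]
Then $\|\om\|_1\le C_0a\ell^2$, and
\[
\varpi\ls\om\ls a|x|^{-1}(1+|x|)^{-3}.
\]
This gives $\|\om\|_2\ls a$ and $\om*\om\ls a\varpi$. For $|x|\le\ell$ we have $f=f_0$ and $W=0$. For $|x|\ge\ell$ we have $v+|\nabla\om|+|\Delta\om|\ls\varpi$. The remaining bounds in \eqref{om} follow.

Finally, let $\kappa$ be $\sigma$ or $\fe$. It is even and nonnegative, and $\kappa\ls a^2|x|^{-4}$ for $|x|\ge Ra$. Therefore
\[
\int\kappa=4\pi a+O(a^2),\qquad\int\kappa\min(1,|x|^2)\ls a^2 .
\]
A second order Taylor expansion of $F$ now gives \eqref{del}. \qed

\end{document}
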